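\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Dopt}{\mathcal{D}^{\mathbf{opt}}_N}
\newcommand{\Dlp}{\mathcal{D}^{\mathbf{lp}}_N}
\newcommand{\olopt}{\overline{\mathbf{opt}}}
\newcommand{\ollp}{\overline{\mathbf{lp}}}
\newcommand{\blp}{\textsf{BasicLP}}
\newcommand{\walk}{\mathsf{w}}
\DeclareMathOperator{\E}{E}

\title{From Integrality Gaps to Linear Query Lower Bounds\\ for Bounded-Degree CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yoshida (STOC 2011) proved that, for every bounded-degree constraint satisfaction problem (CSP), beating the integrality gap of the basic LP takes $\Omega(\sqrt n)$ queries.

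We raise the exponent according to how fast correlations decay in the LP solution.
(i) For every CSP and every $p\ge4$, a solution whose correlations along walks have summable $p$-th powers gives a lower bound of $\Omega(n^{1/2+1/(p-2)})$ adaptive queries. At $p=4$ this is $\Omega(n)$.
(ii) The exponent is optimal for every $p$. It is matched by an algorithm that tells a random regular graph from every regular graph with a large cut.
(iii) Approximating \textsf{Max Cut} within $13/15\approx0.867$ takes $\Omega(n)$ queries. The earlier linear bound was for the ratio $16/17$, and the new ratio lies below the Goemans--Williamson constant.
\end{abstract}

\section{Introduction}

A CSP $\Lambda$ is given by predicates of arity at most $s$ over an alphabet $[q]$. In the \emph{bounded-degree model}, an instance has $n$ variables, each occurring in at most $t$ constraints, and a query returns the $i$-th constraint of a chosen variable. We write $\olopt(\calI)$ for the largest satisfiable fraction of the weight of an instance $\calI$, and $\ollp(\calI)$ for the normalized value of its basic LP relaxation \blp. The integrality gap curve is $S_\Lambda(c)=\inf\{\olopt(\calI):\ollp(\calI)\ge c\}$.

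Yoshida~\cite{Yos11a} showed that this curve describes the power of constant-time algorithms. Constantly many queries attain it, up to an arbitrarily small error. On the other hand, distinguishing $\olopt\ge c$ from $\olopt\le S_\Lambda(c)+\epsilon$ takes $\Omega(\sqrt n)$ queries once $t$ is a large enough constant. His argument stops at $\sqrt n$ because an algorithm then begins to find cycles. We show that it may find linearly many cycles and still learn almost nothing.

The \emph{maximal correlation} of two random variables is the largest correlation between a function of one and a function of the other (zero if either is constant). Let $(x,\mu)$ be a feasible solution to \blp\ for $\calI$. A \emph{walk of length $\ell$} is a sequence $\walk=(v_0,P_1,v_1,\dots,P_\ell,v_\ell)$, where $v_{i-1}\ne v_i$ are variables of the constraint $P_i$ and $P_i\ne P_{i+1}$. Draw a value for $v_0$ from $x_{v_0}$, and then a value for each $v_i$ from $\mu_{P_i}$ conditioned on the previous value. Let $\theta(\walk)$ be the maximal correlation of the first and last values. We call the solution \emph{$p$-mixing} if
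\[
\sum_{\walk\text{ of length }\ell}\theta(\walk)^p\le e^{o(\ell)},
\qquad\text{and we put}\qquad
\gamma(p)=\frac12+\frac1{p-2}.
\]
For example, if any two variables have maximal correlation at most $\theta$ under each $\mu_P$, it suffices that $(t-1)(s-1)\theta^p\le1$.

An \emph{$N$-lift} of $\calI$ has $N$ copies of each variable and of each constraint. Whenever $v$ occurs in $P$, the copies of $v$ are joined to those of $P$ by a perfect matching. In a \emph{random lift}, these matchings are uniform and independent. Lifts have the same maximum degree as $\calI$. Our main result is the following.

\begin{theorem}\label{thr:main}
Let $\calI$ be an instance of any CSP, with $n_0$ variables, $m_0$ constraints and weights in $[1,w]$. Suppose that $\calI$ has a $p$-mixing solution of normalized value $c$, where $p\ge4$, and let $\epsilon>0$. Any algorithm that accepts every lift $\calJ$ of $\calI$ with $\olopt(\calJ)\ge c-\epsilon$ and rejects a random lift, each with probability at least $3/5$, makes $\Omega(n^{\gamma(p)})$ queries. In particular, this many queries are needed to distinguish
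\[
\olopt(\calJ)\ge c-\epsilon\quad\text{from}\quad\olopt(\calJ)\le\olopt(\calI)+3w\sqrt{s(n_0/m_0)\ln q}.
\]
For $p=4$ the bound is $\Omega(n)$.
\end{theorem}

By choosing the degree, we obtain a trade-off between soundness and query complexity for every integrality gap.

\begin{corollary}\label{cor:gap}
Let $\Lambda$ be a CSP with a satisfiable predicate, and let $\epsilon\in(0,1)$.
\begin{enumerate}
\item[(i)] Suppose that $\calI$ has an LP solution of normalized value $c$ whose pairwise maximal correlations are at most $\theta\in(0,1)$. For every $p\ge4$, distinguishing $\olopt\ge c-\epsilon$ from $\olopt\le\olopt(\calI)+6\sqrt{s^3\theta^p\ln q}+\epsilon$ at degree $\lceil\theta^{-p}/s\rceil$ takes $\Omega(n^{\gamma(p)})$ queries.
\item[(ii)] For every $c\in(0,1)$, distinguishing $\olopt\ge c$ from $\olopt\le S_\Lambda(c)+\epsilon$ at degree $O(s^2\epsilon^{-2}\log q)$ takes $\Omega(n^{1/2+\delta})$ queries, where $\delta=\Omega\bigl((1-c)\epsilon/\log(sq/\epsilon)\bigr)$.
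\end{enumerate}
\end{corollary}

Thus the lower bound of~\cite{Yos11a} improves polynomially for every CSP and every $c<1$. At $c=1$ no such general improvement exists, since bipartiteness is testable with $\tilde O(\sqrt n)$ queries~\cite{GR99}.

Next we show that $\gamma(p)$ is the right exponent. For even $d\ge4$, a \emph{random $d$-regular graph} means the union of $d/2$ uniformly random permutations. An algorithm \emph{refutes cuts of size $c$} if it rejects a random $d$-regular graph with probability at least $2/3$, and accepts with probability at least $2/3$ every $d$-regular multigraph in which some cut contains at least a $c$-fraction of the edges. Put
\[
D=d-1,\qquad c_d(p)=\frac12+\frac{D^{1/p}+D^{1-1/p}}{2d}.
\]
For $p\ge2$, this function increases continuously to $1$.

\begin{theorem}\label{thr:cut}
Let $d\ge4$ be even.
\begin{enumerate}
\item[(i)] Let $p\ge4$, let $\epsilon>0$, and let $k$ be an integer with $1/2\le k/d\le c_d(p)$. Refuting cuts of size $k/d-\epsilon$ takes $\Omega(n^{\gamma(p)})$ queries.
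\item[(ii)] For $p>4$ and $\gamma'>\gamma(p)$, cuts of size $c_d(p)$ can be refuted with $O(n^{\gamma'})$ queries.
\end{enumerate}
\end{theorem}

This determines the exponent just below every $k/d<1$. Linearly many queries are needed if $k/d\le c_d(4)$. Otherwise $k/d=c_d(p)$ for some $p>4$, and the optimal exponent at $k/d-\epsilon$ tends to $\gamma(p)$ as $\epsilon\to0$. As $d$ and $k$ vary, these values of $p$ are dense in $[4,\infty)$. Hence the exponent in Theorem~\ref{thr:lift}, from which all our lower bounds follow, cannot be raised for any $p$.

\begin{corollary}\label{cor:cut}
For some $\delta>0$, computing a value between $\frac{13}{15}\mathbf{opt}-\delta n$ and $\mathbf{opt}$ for \textsf{Max Cut} instances of degree at most $82$ takes $\Omega(n)$ queries.
\end{corollary}

So the polynomial-time ratio $0.878$ of~\cite{GW95} cannot be reached with $o(n)$ queries.

We do not determine the worst-case query complexity of every gap problem, which Fei~\cite{Fei25} asks for. Our algorithm is required to reject only random graphs, and the best ratio for \textsf{Max Cut} with $o(n)$ queries remains open. Also, Theorem~\ref{thr:main} loses $\epsilon$ in completeness.

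\paragraph{Related Work:}
Bounds of the form $n^{1/2+\delta}$ were proved for particular predicates, including 2-XOR, by Yoshida~\cite{Yos11b}, and for \textsf{Max Cut} by Chiplunkar et al.~\cite{CKKMP18}. Wan and Xu~\cite{WX26} study a noisy planted problem on unions of random matchings, and their results include a linear adaptive bound for two matchings. Bogdanov, Obata and Trevisan~\cite{BOT02} proved linear bounds for 3-LIN and, by reduction, for beating $16/17$ on \textsf{Max Cut}. Testing satisfiability takes linearly many queries exactly for the CSPs of unbounded width~\cite{Fei25,Yos26}. Fei, Minzer and Wang~\cite{FMW26} proved streaming versions of the $\sqrt n$ bound for all CSPs, and of the linear bound for predicates supporting pairwise independence. Pairwise independence is the limit $\theta\to0$ of Corollary~\ref{cor:gap}(i).

\paragraph{Proof Overview:}
The exponent has a simple heuristic explanation. Two search trees of size $Q$ are joined by about $Q^2/n$ edges, and each resulting path between the roots has bias about $Q^{-2/p}$. The bias becomes visible when $Q^{2-4/p}\approx n$.

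As in~\cite{Yos11a}, we compare a random lift with a lift in which the LP solution is planted. We plant it inside random blocks of constant size. This keeps the likelihood ratio local and leaves the unplanted lift exactly uniform. For a fixed set of observed edges, information-percolation bounds~\cite{AB18,PW18} would suggest summing squared correlations over subgraphs. An adaptive algorithm, however, can steer toward favorable observations. We handle this by dividing a high moment of the likelihood ratio by a power of the subgraph sum, and showing that the quotient has bounded expectation under every strategy. The potential we use weights Fourier coefficients by level, an idea found in~\cite{KK19}. To bound the subgraph sum, we orient each subgraph and move all the decay onto the edges that point down the search forest, as in the Schur test on trees. This turns squares into fourth powers.

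For \textsf{Max Cut} we plant a cut containing exactly $k$ edges at each vertex. Bandeira et al.~\cite{BBKMW21} used such equitable plantings to study polynomial-time refutation. Our algorithm counts collisions of random walks, as in expansion testing~\cite{GR00}, and splits its budget over dyadic scales in the manner of Levin.

\paragraph{Organization:}
Section~\ref{sec:pre} collects definitions and tools. Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:lower} proves a general lower bound for lifts from three lemmas, whose proofs are in Appendix~\ref{apx}. Section~\ref{sec:app} derives the lower bounds stated above.

\section{Preliminaries}\label{sec:pre}
\subsection{Definitions}

We write $V(P)$ for the set of variables of a constraint $P$. A solution to \blp\ consists of distributions $x_v$ on $[q]$ and $\mu_P$ on $[q]^{V(P)}$ such that $\mu_P$ has marginals $x_v$. Its normalized value is the weighted average of $\E_{\beta\sim\mu_P}P(\beta)$.

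Let $B$ be a finite multigraph without loops. Each edge consists of two \emph{half-edges}, one at each end. An $N$-lift of $B$ replaces each node by $N$ copies and each edge by a perfect matching. A query to a lift names a half-edge and returns the one matched to it.

\begin{definition}
A \emph{scheme} on $B$ assigns to each edge $e$ a distribution $\pi_e$ with finite support $\Omega_e$. It assigns to each node $u$ a joint distribution $\nu_u$ of labels for the half-edges at $u$, with marginals $\pi_e$.

A non-backtracking walk $\walk=(e_0,\dots,e_\ell)$ defines a Markov chain of labels, in which consecutive labels are coupled by $\nu_u$ at the node passed through. Let $\theta(\walk)$ be the maximal correlation of its two ends. The scheme is \emph{$p$-mixing} if the sum of $\theta(\walk)^p$ over walks of length $\ell$ is at most $e^{o(\ell)}$.
\end{definition}

Equivalently, $\theta(\walk)$ is the norm of the product of the conditional expectation operators along $\walk$, acting on the spaces $L^2_0(\pi_e)$ of mean-zero functions. For a set of half-edges, $\pi$ denotes the product of their label distributions. Every function $f$ of their labels has the Efron--Stein decomposition $f=\sum_Sf_S$. Here $f_S$ depends only on the coordinates in $S$ and has mean zero in each of them.

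\subsection{Basic Tools}

We use two published results.

\begin{lemma}[Feige~\cite{Fei06}]\label{lmm:feige}
The average of $R$ i.i.d.\ non-negative random variables of mean $m$ is at most $(1+1/R)m$ with probability at least $1/13$.
\end{lemma}

\begin{lemma}[Friedman~\cite{Fri08}]\label{lmm:friedman}
With probability $1-o(1)$, all adjacency eigenvalues of a random $d$-regular graph but the largest have absolute value at most $2\sqrt{d-1}+o(1)$.
\end{lemma}

For an integer $k\ge2$, let $\psi(X,Y)=X^k/Y^{k-1}$ for $X,Y\ge0$, with $\psi(0,0)=0$ and $\psi(X,0)=\infty$ for $X>0$.

\begin{lemma}\label{lmm:psi}
(i) $\psi(X+X',Y+Y')\le\psi(X,Y)+\psi(X',Y')$.
(ii) Let $f$ be a fixed vector and $\chi$ a mean-zero random vector in a Euclidean space, with $|\chi|^2\le X$ always. Then $\E|f+\chi|^{2k}\le(|f|^2+6^kX)^k$.
\end{lemma}
\begin{proof}
Part (i) holds because $\psi$ is convex and homogeneous of degree one. For (ii), expand $(|f|^2+2\langle f,\chi\rangle+|\chi|^2)^k$ into $3^k$ terms. Those linear in $\chi$ have mean zero. A term of degree $j\ge2$ in $\chi$ is at most $2^k|f|^{2k-j}X^{j/2}\le2^k(|f|^{2k-2}X+X^k)$.
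\end{proof}

The next lemma is a quantitative form of the soundness argument in~\cite{Yos11a}.

\begin{lemma}\label{lmm:wiring}
Form $\calJ$ from $\calI$ by taking equally many copies of each constraint and replacing each variable $v$ by a set of copies. Split the occurrences of $v$ into groups, and map each group onto the copies of $v$ by an independent uniformly random map with equal fibers. If $\calJ$ has $n$ variables and $m$ constraints, then with probability at least $1-q^{-n/8}$,
\[
\olopt(\calJ)\le\olopt(\calI)+\kappa,\qquad\kappa=3w\sqrt{s(n/m)\ln q}.
\]
\end{lemma}
\begin{proof}
Fix an assignment to $\calJ$. Its expected normalized value equals that of a product distribution on assignments to $\calI$, so it is at most $\olopt(\calI)$. Expose the at most $sm$ occurrences one at a time. Swapping the images of two occurrences changes the satisfied weight by at most $2w$. By Azuma's inequality, this weight exceeds its mean by $\kappa m$ with probability at most $\exp(-\kappa^2m/(8sw^2))=q^{-9n/8}$. The total weight is at least $m$, so a union bound over the $q^n$ assignments finishes the proof.
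\end{proof}

\section{An Algorithm for Refuting Large Cuts}\label{sec:alg}

This section proves Theorem~\ref{thr:cut}(ii). Let $\mathbf J$ be the $n\times n$ matrix with all entries $1/n$, and let $L=\lceil\log_2n\rceil$.

\begin{lemma}\label{lmm:test}
Let $W$ be a symmetric stochastic matrix whose rows can be sampled. Let $\beta>0$, $\epsilon_0=\beta^2\sqrt n+n^{-1/2}$ and $L^4\epsilon_0\le\epsilon\le1$. With $O(L^6\sqrt n/\epsilon)$ samples and error probability $o(1)$, one can distinguish
\begin{enumerate}
\item[(a)] $\|W-\mathbf J\|\le\beta$, from
\item[(b)] $x^T(W^2-\mathbf J)x\ge\epsilon n$ for some $x\in\{\pm1\}^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\phi(u,v)=nW^2(u,v)$. Its mean over uniform pairs is $1$. For each of the at most $L$ powers of two $r\in[\epsilon/8,1]$, draw $\lceil rL^2/\epsilon\rceil$ uniform pairs $(u,v)$. To estimate $\phi(u,v)$, take $R=\lceil L\sqrt n/r\rceil$ samples from each of the rows $u$ and $v$. Let $\hat\phi$ be $n/R^2$ times the number of equal pairs with one sample from each row, so that $\E\hat\phi=\phi$. Call the estimate \emph{low} if $\hat\phi\le1-r/2$. We \emph{flag} a pair if at least a $1/200$-fraction of $L^2$ independent estimates are low, and we answer (b) exactly when some pair is flagged. The number of samples is as claimed.

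In case (b) we have $\E|\phi-1|\ge\epsilon$, and so $\E(1-\phi)_+\ge\epsilon/2$. Also
\[
(1-\phi)_+\le\epsilon/4+\sum_r2r\,\mathbf 1[\phi\le1-r].
\]
Hence some $r$ has $\Pr[\phi\le1-r]\ge\epsilon/(8rL)$, and such a pair is drawn at scale $r$ with probability $1-o(1)$. For this pair, apply Lemma~\ref{lmm:feige} twice: to the conditional mean of $\hat\phi$ given the samples from row $u$, and then to the samples from row $v$. With probability at least $1/169$ we get $\hat\phi\le(1+1/R)^2\phi\le1-r/2$. So the pair is flagged with probability $1-o(1)$.

In case (a) we have $\E(\phi-1)^2=\|W^2-\mathbf J\|_F^2\le n\beta^4$. For a fixed pair,
\[
\operatorname{Var}\hat\phi\le\frac{n\phi}{R^2}+\frac{\Psi}{R},\qquad\Psi(u,v)=n^2\sum_z(W_{uz}^2W_{vz}+W_{uz}W_{vz}^2),
\]
and $\E\Psi=2\|W\|_F^2\le2(1+n\beta^2)$. Call a pair \emph{bad} if $|\phi-1|>r/4$ or $\Psi/R>r^2/L$. A uniform pair is bad with probability at most $16\epsilon_0^2/r^2+2\epsilon_0/r=O(\epsilon_0/r)$. So the expected number of bad pairs drawn is $O(L^3\epsilon_0/\epsilon)=o(1)$. For any other pair, an estimate is low with probability $O(1/L)$ by Chebyshev's inequality. Such a pair is flagged with probability $e^{-\Omega(L^2)}$, and a union bound applies.
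\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:cut}(ii)]
We may assume $\gamma'<1$. Choose $\ell$ with $D^\ell=\Theta(n^{\gamma'})$, and let $W$ be the transition matrix of the non-backtracking walk of length $\ell$. A sample costs $O(\ell)$ queries. If $A$ is the adjacency matrix, then $W=F_\ell(A)$, where $F_0=1$, $F_1(\lambda)=\lambda/d$ and $DF_{\ell+1}=\lambda F_\ell-F_{\ell-1}$.

Let $z_1,z_2$ be the roots of $Dz^2-\lambda z+1$, and let $\alpha(\lambda)=\max|z_i|$. This function is continuous and non-decreasing in $|\lambda|$, and it equals $D^{-1/2}$ for $|\lambda|\le2\sqrt D$. For $\ell\ge1$ the recurrence gives
\[
F_\ell=\frac Dd(z_1^\ell+z_2^\ell)+\frac{D-1}{d}\sum_{0<i<\ell}z_1^iz_2^{\ell-i}.
\]
So $|F_\ell|\le(\ell+1)\alpha^\ell$ always, and $|F_\ell|\ge\alpha^\ell/2$ when $|\lambda|\ge2\sqrt D$.

By Lemma~\ref{lmm:friedman}, a random graph satisfies (a) with $\beta^2=n^{-\gamma'+o(1)}$, with probability $1-o(1)$. Now let $x$ be a cut of size at least $c_d(p)$, and put $\lambda_p=D^{1/p}+D^{1-1/p}$. Then $x^TAx\le-\lambda_pn$ and $\alpha(\lambda_p)=D^{-1/p}$. All eigenvalues are at least $-d$, so at least a $1/(d\ell)$-fraction of $\|x\|^2$ lies on eigenvalues at most $-\lambda_p+1/\ell$. Since $W^2-\mathbf J\succeq0$, (b) holds with $\epsilon=n^{-2\gamma'/p-o(1)}$.

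Finally, $\gamma'>\gamma(p)$ means that $1/2+2\gamma'/p<\gamma'$. Hence Lemma~\ref{lmm:test} applies, and it uses $O(n^{\gamma'})$ queries.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Fix a scheme on $B$. A labeling of the half-edges of a lift is \emph{$\epsilon$-good} if it has two properties. For each node $u$ of $B$, the empirical distribution of the labels at the copies of $u$ is within $\epsilon$ of $\nu_u$ in total variation. For each edge $e$ of $B$, at most an $\epsilon$-fraction of its copies have different labels on their two halves.

\begin{theorem}\label{thr:lift}
Suppose that the scheme is $p$-mixing with $p\ge4$, and let $\epsilon>0$. There is a $\delta>0$ such that, for all large $N$, some distribution $\Dlp$ on $N$-lifts satisfies the following.
\begin{enumerate}
\item[(i)] With probability $1-o(1)$, the lift has an $\epsilon$-good labeling.
\item[(ii)] For any algorithm making at most $\delta N^{\gamma(p)}$ queries, the acceptance probabilities on $\Dlp$ and on a random lift differ by at most $\epsilon$.
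\end{enumerate}
\end{theorem}

First replace each $\nu_u$ by $(1-\epsilon/2)\nu_u+(\epsilon/2)\pi$. This multiplies $\theta(\walk)$ by $(1-\epsilon/2)^\ell$. So we can fix $\ell_0$ with
\begin{equation}\label{eq:decay}
\sum_{\walk\text{ of length }\ell_0}\theta(\walk)^p\le1/4.
\end{equation}
Let $M$ be a sufficiently large constant.

\paragraph{Construction of $\Dopt$:}
For each edge $e$ of $B$, order the $N$ half-edges on each side uniformly at random. Cut both lists at the same fixed positions into pieces of size $M$ or $M+1$. Two corresponding pieces form a \emph{block}. Match the two sides of each block by an independent uniform bijection $y$. The result is exactly a random lift.

\paragraph{Construction of $\Dlp$:}
Form the blocks in the same way. Independently label each copy of each node $u$ according to $\nu_u$. In each block, choose $y$ uniformly among the bijections that match the largest number of equal labels.

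\medskip
The half-edges of a block lie at distinct nodes, so their labels are i.i.d.\ from $\pi_e$. The fraction of mismatched pairs is the total variation distance between the empirical distributions of the two sides. Its mean is at most $\sqrt{|\Omega_e|/M}$. Given the blocks, relabeling one node changes the number of mismatches by $O(1)$. Part (i) therefore follows from the bounded differences inequality and the law of large numbers.

Let $L_y(z)$ be the probability of $y$ given the labels $z$ of a block, divided by its uniform probability. Then $\E_yL_y=1$ for uniform $y$. The labels on either side are exchangeable, so $y$ is uniform even given all labels of the other side. Hence $L_y\pi$ is a probability distribution, namely the law of $z$ given $y$, and under it each side has law $\pi$.

\paragraph{The exploration:}
Fix a deterministic algorithm. We give it extra information in \emph{steps} of two kinds. If it queries a half-edge at an unseen node, a \emph{root step} first marks that node as seen. If the block of the queried half-edge $a$ is still hidden, a \emph{block step opens $a$}. This step reveals both lists of the block and $y$, and marks the nodes of the block as seen. By padding, we assume that there are exactly $Q=\lfloor2\delta N^{\gamma(p)}\rfloor$ steps.

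A half-edge is \emph{free} if its node is seen and its block is hidden. For a given step, let $J$ be the set of previously free half-edges in its block, with $J=\emptyset$ for a root step. Let $O$ be the set of half-edges that become free, which we say the step \emph{creates}. There is a constant $\Delta$ with $|J|+|O|\le\Delta$. Given the past, the rest of the block of $a$ is drawn uniformly from the half-edges in hidden blocks on the two sides. So, for small $\delta$ and $C_0=4(M+1)$,
\begin{equation}\label{eq:hit}
\Pr[\text{$j$ given half-edges other than $a$ all lie in $J$}\mid\text{past}]\le(C_0/N)^j.
\end{equation}

Each step has a \emph{local experiment}. For a root step at a copy of $u$, draw labels from $\nu_u$. For a block step, draw the labels of the block from $L_y\pi$, and extend them to each newly seen node by conditioning its distribution $\nu_u$. Let $g$ be the density, relative to $\pi$, of the resulting labels on $J\cup O$. Each single label has its prescribed marginal, so
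\begin{equation}\label{eq:g}
g_\emptyset=1,\qquad g_{\{h\}}=0\ \text{ for every }h.
\end{equation}
For $h$ created by a block step, let $K_h\varphi=\E[\varphi(z_a)\mid z_h]$ in the local experiment, as an operator on mean-zero functions.

The \emph{exploration graph} has the steps as its vertices. A block step is joined by a \emph{tree edge} to its parent, which is the step that created $a$. It is also joined by a \emph{back edge} to the creator of each $h\in J\setminus\{a\}$. We name these edges $a$ and $h$. The tree edges form a rooted forest, and all degrees are at most $\Delta$.

The first lemma replaces the operators $K_h$ by numbers.

\begin{lemma}\label{lmm:norms}
For large $M$ there are constants $\sigma>1$, $\eta>0$ and $C$ with the following property. When $h$ is created, one can give it a number $\tau_h\in[\eta,\sigma^{-3}]$ and a Euclidean norm $|\cdot|_h$ on the mean-zero functions of its label, within a factor $C$ of the $L^2$ norm, so that in every execution:
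\begin{enumerate}
\item[(i)] If $h$ is created by opening $a$, then $|K_h\varphi|_h^2\le\tau_h|\varphi|_a^2$.
\item[(ii)] Let $b(i,i')$ be the product of $\sigma^5\tau_h^2$ over the tree edges from $i$ down to $i'$, and let it be zero if $i'$ is not in the subtree of $i$. Then $\sum_{i'}b(i,i')\le\Xi:=CQ^{1-4/p}$ for every $i$.
\end{enumerate}
\end{lemma}

The blocks have the same law under both distributions. Thus the likelihood ratio of the transcript is
\[
Z=\E_z\prod_{\text{revealed blocks}}L_y(z),
\]
where $z$ is the independent labeling of the nodes. For a parameter $\omega>0$, define
\[
Y=\sum_H\omega^{\mathrm{back}(H)}\prod_{h\in H}\sigma\tau_h.
\]
Here $H$ ranges over the edge sets of the exploration graph in which no vertex has degree exactly one, and $\mathrm{back}(H)$ counts back edges. The empty set contributes $1$.

\begin{lemma}\label{lmm:moment}
There are constants $k\ge2$ and $C_1$ such that, for small $\delta$ and $\omega=(C_1Q/N)^{1/(k-1)}$, we have $\E\,\psi\bigl((Z-1)^2,Y-1\bigr)\le e^\Delta$ under $\Dopt$.
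\end{lemma}

\begin{lemma}\label{lmm:cycles}
With this $\omega$ and any $\epsilon'>0$, if $\delta$ is small and $N$ is large, then $\Pr[Y-1>\epsilon']\le\epsilon'$ under $\Dopt$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thr:lift}]
It remains to prove (ii). By the last two lemmas and Markov's inequality,
\[
(Z-1)^{2k}\le(4e^\Delta/\epsilon)(\epsilon')^{k-1}
\]
except with probability $\epsilon/4+\epsilon'$. For small $\epsilon'$, this gives $\Pr[|Z-1|>\epsilon/2]\le\epsilon/2$. So the total variation distance between the transcripts is $\E(1-Z)_+\le\epsilon$. Randomized algorithms are handled by averaging over their coins.
\end{proof}

\section{Applications to CSPs}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thr:main}]
Let $B$ be the incidence graph of $\calI$. Give the node $P$ the distribution $\mu_P$. At the node $v$, put a single sample of $x_v$ on all half-edges. This is a $p$-mixing scheme, and the lifts of $B$ are the lifts of $\calI$. A CSP query is answered by at most $s$ half-edge queries.

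Given an $\epsilon_1$-good labeling, assign each variable the label of one of its half-edges. For each $P$, all but a $2s\epsilon_1$-fraction of its copies then receive exactly their own labels. So the assignment has normalized value at least $c-(2s+1)\epsilon_1$. Theorem~\ref{thr:lift} with small $\epsilon_1$ gives the first claim. The second follows from Lemma~\ref{lmm:wiring}, with one group for each incidence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
(i) By repeating constraints, make $\calI$ unweighted while changing normalized values by at most $\epsilon/2$. Let $t=\lceil\theta^{-p}/s\rceil$. Apply Lemma~\ref{lmm:wiring} with $t$ copies of each constraint, $\deg(v)$ copies of each variable $v$, and one group per variable. We obtain an instance $\calI'$ of degree $t$, with at most $s/t$ variables per constraint and $\olopt(\calI')\le\olopt(\calI)+3s\sqrt{(\ln q)/t}$. It inherits the LP solution, which is $p$-mixing because $(t-1)(s-1)\theta^p\le1$. Apply Theorem~\ref{thr:main} to $\calI'$. The two losses in soundness total at most $6s\sqrt{(\ln q)/t}\le6\sqrt{s^3\theta^p\ln q}$.

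(ii) Choose $\calI$ with $\ollp(\calI)\ge c$ and $\olopt(\calI)\le S_\Lambda(c)+\epsilon/4$. To many disjoint copies of $\calI$, add disjoint satisfiable constraints carrying between $\epsilon/8$ and $\epsilon/4$ of the total weight. Now $\olopt\le S_\Lambda(c)+\epsilon/2$ and $\ollp\ge c+2\epsilon_1$, where $\epsilon_1=(1-c)\epsilon/16$. Replace each $\mu_P$ by $(1-\epsilon_1)\mu_P+\epsilon_1\bigotimes_vx_v$. The value is still at least $c+\epsilon_1$, and the pairwise correlations are at most $\theta=1-\epsilon_1$. Apply (i) with error $\epsilon_1$ and the least $p\ge4$ such that $6\sqrt{s^3\theta^p\ln q}\le\epsilon/4$. Then $p=O(\epsilon_1^{-1}\log(sq/\epsilon))$, and the degree is as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:cut}(i)]
Let $B$ consist of a node $v$ and nodes $P_1,\dots,P_{d/2}$, each joined to $v$ by two edges. If we read the copies of $v$ as vertices and the copies of $P_i$ as edges, a random lift is a random $d$-regular graph.

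Labels are pairs of signs. At $v$, draw a uniform sign $x$, put $(x,-x)$ on $k$ uniformly chosen half-edges, and put $(x,x)$ on the others. At $P_i$, draw $(x,x')$ from the resulting marginal, which is symmetric, and use the two labels $(x,x')$ and $(x',x)$. An $\epsilon_1$-good labeling gives a cut of size $k/d-O(\epsilon_1)$.

Put $\lambda=2k-d$. Along any non-backtracking walk, the signs $x_0,x_1,\dots$ at successive visits to $v$ satisfy
\[
\E[x_{i+1}\mid x_{i-1},x_i]=-\frac{\lambda x_i+x_{i-1}}D,\qquad
\E[x_ix_{i+1}\mid x_{i-1},x_i]=-\frac{\lambda+x_{i-1}x_i}D.
\]
So the eigenvalues of the transition operator on mean-zero functions of $(x_i,x_{i+1})$ are $-1/D$ and the roots of $Dz^2+\lambda z+1$. Since $0\le\lambda\le D^{1/p}+D^{1-1/p}$, all have modulus at most $D^{-1/p}$. There are $O(D^\ell)$ walks with $\ell$ visits to $v$, so the scheme is $p$-mixing. Apply Theorem~\ref{thr:lift}.
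\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
For $d=82$ we have $c_d(4)=\frac12+\frac{3+27}{164}=\frac{56}{82}$, and $\frac{13}{15}\cdot\frac{56}{82}>0.5918$. By Theorem~\ref{thr:cut}(i), it suffices to show that a random $82$-regular graph has no cut of size $0.5917$, with probability $1-o(1)$.

Fix $x\in\{\pm1\}^n$ and consider one random permutation. By Stirling's formula, the pairs of signs on its $n$ edges have a given empirical distribution with probability at most $n^{O(1)}e^{-nI}$, where $I$ is the mutual information of that distribution. Its two marginals are equal, so under their product the signs differ with probability at most $1/2$. If a $(1/2+r)$-fraction of the edges is cut, the data processing inequality therefore gives
\[
I\ge\mathrm{KL}\bigl(\tfrac12+r_+\,\big\|\,\tfrac12\bigr)\ge2r_+^2+\tfrac43r_+^4.
\]
The last expression is convex in $r$. Hence $x$ cuts at least a $(1/2+r)$-fraction of the edges of all $41$ permutations with probability at most $n^{O(1)}\exp(-41n(2r^2+\frac43r^4))$. For $r=0.0917$ we have $41(2r^2+\frac43r^4)>0.6933>\ln2$. A union bound over $x$ completes the proof.
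\end{proof}

\appendix
\section{Proofs from Section~\ref{sec:lower}}\label{apx}

\subsection{Proof of Lemma~\ref{lmm:norms}}

Consider a block with sides of size $M'\in\{M,M+1\}$. For half-edges $a\ne a'$ of the block, consider the operator $\varphi\mapsto\E[\varphi(z_a)\mid z_{a'}]$ under $L_y\pi$, on mean-zero functions. It is zero if $a$ and $a'$ are on the same side. Otherwise, by symmetry, it depends only on whether $y$ matches $a$ to $a'$. Call it $\kappa$ if so, and $\kappa'$ if not. Matched labels agree with probability $1-O(M^{-1/2})$, so $\kappa$ tends to the identity as $M\to\infty$. Since $\E_yL_y=1$, we have $\kappa+(M'-1)\kappa'=0$, and thus $\|\kappa'\|\le1/(M-1)$.

Each $K_h$ is one of $0,\kappa,\kappa'$ followed by a conditional expectation operator of a node. A \emph{chain} from $h_0$ is a sequence $h_0,\dots,h_\ell$ in which $h_j$ is created by opening $h_{j-1}$. Its operator is $K=K_{h_\ell}\cdots K_{h_1}$.

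We sum $\|K\|^p$ over the chains of length $\ell_0$ from $h_0$. The chains that use only $\kappa$ project to distinct non-backtracking walks in $B$. By~\eqref{eq:decay}, they contribute at most $1/4+o(1)$ as $M\to\infty$. If $d_B$ is the maximum degree of $B$, the other chains contribute at most
\[
\bigl(d_B+d_BM(M-1)^{-p}\bigr)^{\ell_0}-d_B^{\ell_0}=o(1).
\]
Fix $M$ so that the total is at most $1/2$. By submultiplicativity, with $\rho=2^{-1/(p\ell_0)}$,
\begin{equation}\label{eq:chains}
\sum_{\text{chains of length $\ell$ from }h_0}\|K\|^p=O(\rho^{p\ell}).
\end{equation}

Let $\eta\in(0,\rho]$. If $h$ is created by a root step, set $\tau_h=\rho$ and $G_h=\mathrm{Id}$. If it is created by opening $a$, set
\[
\tilde G_h=K_hG_aK_h^*+\eta\,\mathrm{Id},\qquad\tau_h=\min\{\rho,\|\tilde G_h\|\},\qquad G_h=\tilde G_h/\tau_h.
\]
Define $|\varphi|_h^2=\langle\varphi,G_h^{-1}\varphi\rangle$. Part (i) follows from $K_hG_aK_h^*\preceq\tau_hG_h$.

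Clearly $\tau_h\ge\eta$, $G_h\succeq\eta\,\mathrm{Id}$ and $\|G_h\|\ge1$. Moreover, $\|G_h\|=1$ unless $\tau_h=\rho$. Unroll the recursion back to the last half-edge with $\|G\|=1$, and use the bound $\|K\|^2=O(\rho^{2\ell})$ from~\eqref{eq:chains}. This gives $\|G_h\|=O(\sum_{j\ge0}\rho^{-j-1}\rho^{2j})\le C'$, with $C'$ independent of $\eta$. So the norms are uniformly equivalent to the $L^2$ norm.

Unrolling along any chain gives
\[
\tau_{h_1}\cdots\tau_{h_\ell}\le\tau_{h_1}\cdots\tau_{h_\ell}\|G_{h_\ell}\|\le C'\|K\|^2+\ell\eta.
\]
By~\eqref{eq:chains}, we can choose $\ell_1$ large and then $\eta$ small so that $\sum(\tau_{h_1}\cdots\tau_{h_{\ell_1}})^{p/2}\le1/2$, where the sum is over the at most $\Delta^{\ell_1}$ chains of length $\ell_1$ from any $h_0$. Finally choose $\sigma>1$ with $\sigma^3\rho\le1$ and $\sigma^{5p\ell_1/4}\le3/2$. The edges of a downward tree path form a chain, so a geometric series gives $\sum_{i'}b(i,i')^{p/4}=O(1)$. This sum has at most $Q$ terms, and H\"older's inequality gives (ii).\qed

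\subsection{Proof of Lemma~\ref{lmm:moment}}

Fix $k\ge2$ with $\sigma^{1-k}\le1/(4\Delta)$. Let $\zeta>0$ be a small constant, and put $C_1=C_0/\zeta^2$. Below, $C$ denotes constants that do not depend on $\zeta$, $\delta$ or $N$.

\paragraph{The state.}
At any time, let $\partial$ be the set of free half-edges, and define a function of their labels by
\[
f(z'_\partial)=\frac1{\pi(z'_\partial)}\E_z\Bigl[\mathbf 1[z_\partial=z'_\partial]\prod_{\text{revealed blocks}}L_y(z)\Bigr].
\]
Then $f_\emptyset$ is the current value of $Z$. For $S\subseteq\partial$, we measure $f_S$ in the tensor product of the norms $|\cdot|_h$. Let
\[
Y_S=\sum_H\omega^{\mathrm{back}(H)}\prod_{h\in H\cup S}\sigma\tau_h,
\]
where $H$ ranges over the edge sets that leave no vertex of degree one when each $h\in S$ is counted toward the degree of its creator. Thus $Y_\emptyset=Y$. Put
\[
U_S=\psi(|f_S|^2,Y_S)\quad(S\ne\emptyset),\qquad U_\emptyset=1+\psi\bigl((Z-1)^2,Y-1\bigr).
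\]
Since $Z^2\le2+2(Z-1)^2$, Lemma~\ref{lmm:psi}(i) gives $\psi(|f_\emptyset|^2,Y_\emptyset)\le2^kU_\emptyset$.

\paragraph{One step.}
Primes now denote values after a step. By the definition of $g$, we have $f'=\E_{z_J\sim\pi}[fg]$. For $S\subseteq\partial\setminus J$ and $T\subseteq O$, it follows that
\[
f'_{S\cup T}=\sum_I\E_{z_I\sim\pi}[f_{S\cup I}\,g_{I\cup T}],\qquad
Y'_{S\cup T}=\prod_{h\in T}(\sigma\tau_h)\sum_I\omega^{j(I)}Y_{S\cup I},
\]
where $j(I)=|I\setminus\{a\}|$. Both sums run over $I\subseteq J$ with $|I|+|T|\ne1$: the first by~\eqref{eq:g}, and the second by the degree condition at the new vertex. Each map $f_{S\cup I}\mapsto\E_{z_I}[f_{S\cup I}g_{I\cup T}]$ is the identity on the coordinates in $S$ and involves at most $\Delta$ others, so it has norm at most $C$. We derive three bounds.

If $T\ne\emptyset$, then Lemma~\ref{lmm:psi}(i) and $\tau_h\ge\eta$ give
\begin{equation}\label{eq:u1}
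U'_{S\cup T}\le C\sum_{I:\,|I|+|T|\ge2}\omega^{(1-k)j(I)}U_{S\cup I}.
\end{equation}
If $J=\{a\}$ and $T=\{h\}$, the only term is $K_h$ applied to $f_{S\cup\{a\}}$. By Lemma~\ref{lmm:norms}(i),
\begin{equation}\label{eq:u2}
U'_{S\cup\{h\}}\le\tau_h\sigma^{1-k}U_{S\cup\{a\}}\le U_{S\cup\{a\}}/(4\Delta).
\end{equation}
Suppose that $T=\emptyset$. The term $I=\emptyset$ is $f_S$. For $I\ne\emptyset$ we have $g_I=(L_y)_I$, which has mean zero over $y$. Under $\Dopt$, the bijection $y$ is uniform given the past and the block, and neither $Y'_S$ nor the norm on $S$ depends on it. Both parts of Lemma~\ref{lmm:psi} now give
\begin{equation}\label{eq:u3}
\E_yU'_S\le U_S+C\sum_{I:\,|I|\ge2}\omega^{(1-k)j(I)}U_{S\cup I}.
\end{equation}
For $S=\emptyset$, we apply this argument to $Z-1$ and $Y-1$. By induction, these bounds also show that every $U_S$ is finite.

\paragraph{The potential.}
After $i$ steps, let
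\[
\Phi_i=\sum_{S\subseteq\partial}m_i(|S|)\,U_S,\qquad m_i(r)=\bigl(\sqrt{\zeta/Q}\,e^{-i/Q}\bigr)^r\sqrt{r!}.
\]
We claim that $\E[\Phi_{i+1}\mid\text{past}]\le e^{\Delta/Q}\Phi_i$. Since $\Phi_0=1$ and $\Phi_Q\ge U_\emptyset$, this proves the lemma.

Substitute \eqref{eq:u1}--\eqref{eq:u3} into $\Phi_{i+1}$. We bound the expected coefficient of $U_R$ for a fixed $R\subseteq\partial$ of size $r$. It occurs only with $I=R\cap J$ and $S=R\setminus J$. Write $m=m_{i+1}$ and $\xi=\zeta(r+\Delta)/Q$. As $r\le\Delta Q$, we have $\xi\le2\Delta\zeta\le1$. For integers $l$ with $|l|\le\Delta$ and $r+l\ge0$, the definition of $m$ gives $m(r+l)\le C\xi^{l/2}m(r)$. By~\eqref{eq:hit} and the choice of $\omega$,
\[
\omega^{(1-k)j}\Pr[j(R\cap J)=j]\le(\omega^{1-k}C_0r/N)^j\le(\zeta\xi)^j.
\]
So the terms with given $j=j(I)$ and $|T|$ contribute at most
\begin{equation}\label{eq:term}
C(\zeta\xi)^j\,\xi^{(|T|-|I|)/2}\,m(r).
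\end{equation}

Suppose that the step is a root step or that $a\notin R$. The term $I=T=\emptyset$ contributes at most $m(r)$. Every other term has $|I|=j$ and $j+|T|\ge2$, so~\eqref{eq:term} is at most $C\xi m(r)$. When $C\zeta\le1$, the coefficient is at most
\[
(1+C\xi)e^{-r/Q}m_i(r)\le e^{\Delta/Q}m_i(r).
\]

Suppose that $a\in R$. Then $|I|=j+1$ and $j+|T|\ge1$, and~\eqref{eq:term} equals $C\zeta^j\xi^{(j+|T|-1)/2}m(r)$. This is at most $C\sqrt\zeta\,m(r)$ unless $j=0$ and $|T|=1$. By~\eqref{eq:u2}, these exceptional terms contribute at most $m(r)/4$ when $J=\{a\}$. Otherwise they contribute at most $Cm(r)$, and $J\ne\{a\}$ has probability at most $CQ/N$. For small $\zeta$ and $\delta$, the coefficient is therefore at most $m(r)\le m_i(r)$. This proves the claim.\qed

\subsection{Proof of Lemma~\ref{lmm:cycles}}

Let $A=1/(1-\sigma^{-1})$. Since $\gamma(p)(2-4/p)=1$, we have $Q\Xi/N=O(\delta)$. We write $i(h)$ for the step that created $h$.

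\paragraph{Back edges are spread out.}
The \emph{load} of a vertex $i$ is $\sum_{i'}b(i,i')\cdot(\text{number of back edges at }i')$. Put $\Gamma=\Delta\Xi$ if $p=4$, and $\Gamma=\ln^2N$ if $p>4$. Call the exploration graph \emph{light} if all loads are at most $\Gamma$. If $p=4$, then $\Gamma$ is constant and $\omega\to0$ with $\delta$. If $p>4$, then $\omega=N^{-\Omega(1)}$. In both cases we may assume that
\begin{equation}\label{eq:small}
A^2\sigma\omega\Gamma\le\min\{1/2,\ln\sigma\}.
\end{equation}

For $p=4$ the graph is always light. Let $p>4$ and fix $i$. Each step adds at most $2\Delta$ to the load of $i$. By~\eqref{eq:hit}, a later step that opens $a$ adds, in conditional expectation, at most
\[
\frac{C_0}N\sum_{h\text{ free}}\bigl(b(i,i(h))+b(i,i(a))\bigr)\le\frac{C_0\Delta}N\bigl(\Xi+Q\,b(i,i(a))\bigr).
\]
Each half-edge is opened at most once, so these bounds always sum to $O(Q\Xi/N)\le1$. Using $e^x\le1+2x$ on $[0,1]$ at each step, we get $\E\exp(\text{load}/(2\Delta))=O(1)$. By Markov's inequality and a union bound, the final graph is light with probability $1-o(1)$.

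\paragraph{Reduction to cycles.}
Give a tree edge $h$ the \emph{weight} $\sigma^{-2}$ when it is directed upward, and $\sigma^4\tau_h^2$ when it is directed downward. Both are at most $\sigma^{-2}$. Give a back edge the weight $\omega$ in either direction. The \emph{inflated weight} of a directed edge is its weight times $\sigma$, with a further factor $A$ for a back edge. All inflated weights are at most $1$. Weights of edge sets are products. Let $\calW$ be the total inflated weight of the directed simple cycles, including those formed by two parallel edges. We claim that, if the graph is light,
\begin{equation}\label{eq:exp}
Y-1\le e^{\calW}-1.
\end{equation}

Let $H\ne\emptyset$ occur in $Y$. By the usual Euler tour argument, $H$ has an orientation in which the in-degree and out-degree of each vertex differ by at most one. Both are then positive at every vertex of $H$. The two weights of a tree edge have geometric mean $\sigma\tau_h$, and $\sigma\tau_h\le1$ for back edges. So either this orientation or its reverse has weight at least the contribution of $H$ to $Y$. Fix that orientation. Choose a directed cycle in each strongly connected component that has no entering edge. These cycles are vertex-disjoint, and all of $H$ is reachable from them.

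We now cover $H$ by edge-disjoint pieces, starting with the cycles. A vertex is covered once one of its edges is. A cycle with $c$ back edges splits into $c\ge1$ tree paths, possibly trivial, each with a unique top vertex. From each top in turn, we \emph{climb}: we follow and cover parent edges for as long as they lie in $H$ and are uncovered. We then have the following invariant.
\begin{quote}
If a vertex is covered and its parent edge lies in $H$, then that edge is covered.
\end{quote}
If uncovered edges remain, then by reachability one of them is directed out of a covered vertex. By the invariant, it is a back edge or it points downward. In the second case its head is uncovered, again by the invariant. That head has an outgoing edge, which is uncovered and is not its parent edge. Continuing in this way, we arrive at a back edge. Cover this downward path and the back edge, and climb from the head of the back edge. This restores the invariant.

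Call such a piece a \emph{hook}. It consists of a downward path, a back edge and an upward path, where either path may be empty. We charge each climbed edge $\sigma^{-2}$, which bounds its weight in either direction. All other edges were traversed along the orientation.

Define a \emph{decoration} of a vertex recursively as a set of distinct hooks starting there, together with a decoration at the far end of each of their edges. With an extra factor $\sigma$ per edge, the hooks starting at a given vertex have total weight at most $\Gamma\cdot\sigma\omega\cdot A\le\ln\sigma$, by lightness and~\eqref{eq:small}. By induction on the depth of the recursion, the decorations of a vertex therefore have total weight at most $e^{\ln\sigma}=\sigma$.

Our covering describes $H$ by a non-empty set of directed cycles, a climb from each top, and a decoration at each vertex of a cycle and at the far end of each edge of these climbs. The description determines $H$, and its weight is at least the contribution of $H$ to $Y$. Summing over decorations gives a factor of at most $\sigma$ per edge. Summing over the length of a climb then gives $\sum_{l\ge0}\sigma^{-l}=A$, once per back edge of a cycle. So each cycle is counted with at most its inflated weight, and~\eqref{eq:exp} follows.

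\paragraph{Counting cycles.}
Let $\Pi(i,i')$ be the total inflated weight of the directed simple paths from $i$ to $i'$, including the trivial path. Between back edges, a simple path first goes up and then goes down. So in a light graph, by~\eqref{eq:small},
\begin{equation}\label{eq:paths}
\sum_{i'}\Pi(i,i')\le\sum_{j\ge0}(A\cdot\Gamma\cdot A\sigma\omega)^j\,A\,\Xi\le2A\Xi.
\end{equation}
A cycle that appears in a given step consists of two edges $h\ne h'$ of $J$ and an older path between $i(h)$ and $i(h')$. By~\eqref{eq:hit}, the conditional expected increase of $\calW$ is at most
\[
\frac{C_0}N\sum_{h\text{ free}}\bigl(\Pi(i(a),i(h))+\Pi(i(h),i(a))\bigr)+\frac{C_0^2}{N^2}\sum_{h,h'\text{ free}}\Pi(i(h),i(h')).
\]
Sum this over the steps that start from a light graph. Loads and $\Pi$ only increase with time, so we may replace $\Pi$ by its value at the last time the graph is light. Each half-edge serves as $a$ at most once. By~\eqref{eq:paths}, in every execution the sum is
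\[
O\Bigl(\frac1N+\frac Q{N^2}\Bigr)\sum_{i,i'}\Pi(i,i')=O(Q\Xi/N)=O(\delta).
\]
Hence $\E[\calW\cdot\mathbf 1[\text{the final graph is light}]]=O(\delta)$. Markov's inequality and~\eqref{eq:exp} finish the proof.\qed

\begin{thebibliography}{99}
\small
\bibitem{AB18} E.~Abbe and E.~Boix. An information-percolation bound for spin synchronization on general graphs. arXiv:1806.03227, 2018.
\bibitem{BBKMW21} A.~Bandeira, J.~Banks, D.~Kunisky, C.~Moore and A.~Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. \emph{COLT}, 2021.
\bibitem{BOT02} A.~Bogdanov, K.~Obata and L.~Trevisan. A lower bound for testing 3-colorability in bounded-degree graphs. \emph{FOCS}, 2002.
\bibitem{CKKMP18} A.~Chiplunkar, M.~Kapralov, S.~Khanna, A.~Mousavifar and Y.~Peres. Testing graph clusterability: algorithms and lower bounds. \emph{FOCS}, 2018.
\bibitem{Fei25} Y.~Fei. Unbounded-width CSPs are untestable in a sublinear number of queries. arXiv:2510.27012, 2025.
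\bibitem{FMW26} Y.~Fei, D.~Minzer and S.~Wang. Near-optimal space lower bounds for streaming CSPs. arXiv:2604.01400, 2026.
\bibitem{Fei06} U.~Feige. On sums of independent random variables with unbounded variance and estimating the average degree in a graph. \emph{SIAM J. Comput.} 35, 2006.
\bibitem{Fri08} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.
\bibitem{GW95} M.~Goemans and D.~Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM} 42, 1995.
\bibitem{GR99} O.~Goldreich and D.~Ron. A sublinear bipartiteness tester for bounded degree graphs. \emph{Combinatorica} 19, 1999.
\bibitem{GR00} O.~Goldreich and D.~Ron. On testing expansion in bounded-degree graphs. ECCC TR00-020, 2000.
\bibitem{KK19} M.~Kapralov and D.~Krachun. An optimal space lower bound for approximating MAX-CUT. \emph{STOC}, 2019.
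\bibitem{PW18} Y.~Polyanskiy and Y.~Wu. Application of information-percolation method to reconstruction problems on graphs. arXiv:1806.04195, 2018.
\bibitem{WX26} M.~Wan and L.~Xu. The $\kappa\rho^2=1$ threshold: noise breaks the birthday scale. arXiv:2612.04105, 2026.
\bibitem{Yos11a} Y.~Yoshida. Optimal constant-time approximation algorithms and (unconditional) inapproximability results for every bounded-degree CSP. \emph{STOC}, 2011.
\bibitem{Yos11b} Y.~Yoshida. Lower bounds on query complexity for testing bounded-degree CSPs. \emph{CCC}, 2011.
\bibitem{Yos26} Y.~Yoshida. Bounded-width CSPs are testable with sublinear queries in the bounded-degree model. arXiv:2612.05371, 2026.
\end{thebibliography}

\end{document}
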